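\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{dof}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Mov}{\overline{\operatorname{Mov}}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\begin{document}
\title{Compactness in Special Real Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The K\"ahler classes of unit volume on a Calabi--Yau threefold $X$ and on its flops form a piecewise cubic hypersurface, which carries the canonical metric of special real geometry. We prove an analogue of Mahler's compactness theorem: a subset of this hypersurface is relatively compact modulo birational automorphisms if and only if the lattice $H^2(X,\Z)$ has bounded covering radius on it. Moreover, a bound for the covering radius at one K\"ahler class leaves only finitely many deformation types, without any assumption on the topology or the Picard number. Both results rest on a sharp criterion, involving three intersection numbers, for a divisor class to become big after a birational contraction.
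\end{abstract}

\section*{Introduction}

In five-dimensional $N=2$ supergravity the kinetic terms
\[ -\tfrac14\sum_{I,J}g_{IJ}(\phi)\,F^I_{\mu\nu}F^{J\,\mu\nu} \]
of the vector fields are determined by a cubic polynomial $h$. The scalar fields take values in the hypersurface $\{h=1\}$, and $g$ is proportional to $-\partial^2\log h$. Cort\'es \cite{C} studied this special real geometry as a subject of its own and classified the homogeneous examples. The examples of most interest in string theory come from a Calabi--Yau threefold $X$. Then $h$ is the cup product and the scalars are the K\"ahler classes of unit volume. Flops join the hypersurfaces of the various birational models of $X$, possibly infinitely many, to one space $\cH(X)$. The moduli space is $\cH(X)/\Bir(X)$, and each of its points defines a metric on the lattice $H^2(X,\Z)$ of magnetic charges.

It is expected that one can leave this moduli space only by letting a gauge coupling tend to zero, that is, by making the lattice sparse. This belongs to the circle of conjectures of Ooguri and Vafa \cite{OV}. Heidenreich and Rudelius \cite{HR} studied it for limits governed by one cubic polynomial. For infinite chains of flops the discussion in \cite{BCLR} appeals to the cone conjecture of Morrison and Kawamata.

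A related question is how far the special geometry determines $X$. Birkar \cite{Bi} bounds $X$ in terms of an integral class which is known to be nef and big. Wilson \cite{W} does so in terms of $c_2$ and an integral class which is known to be movable and big. Such knowledge cannot be read off from the cubic form, because the K\"ahler cone may be arbitrarily thin. For a fixed cubic form and a fixed $c_2$, Wilson overcomes this if the Picard number is at most two or if there are no rigid non-movable surfaces, and under further hypotheses in Picard number three \cite{W,W2}.

In the first part of the paper we prove a criterion which needs no information on the shape of the K\"ahler cone, see Theorem \ref{critThm}. If $H$ is nef and $D$ is any class with
\[ H^2\cdot D>0,\qquad 4\,H^3\,(H\cdot D^2)>3\,(H^2\cdot D)^2, \]
then $D$ becomes nef and big, with explicitly bounded volume, on some birational contraction of $X$. The constants are optimal and do not involve the Picard number. The proof is a minimal model program with scaling in which the scaling parameter moves forwards or backwards according to the sign of $D^3$. Its starting point is the identity $(2ff''-f'^2)'=2ff'''$, which Cort\'es, Nardmann and Suhr \cite{CNS} used for a single cubic polynomial. The region of admissible classes $D$ is an analogue of the Dikin ellipsoid of convex optimization \cite{NN}.

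In the second part we combine the criterion with theorems of Birkar and Szendr\H{o}i and obtain the two main results. By Theorem \ref{mahlerThm}, a subset of $\cH(X)$ is relatively compact modulo $\Bir(X)$ if and only if the covering radius of $H^2(X,\Z)$ is bounded on it. This proves the expectation above for every Calabi--Yau threefold, independently of the cone conjecture. By Theorem \ref{finThm}, the threefolds having one K\"ahler class with bounded covering radius form finitely many deformation types. In both theorems it suffices to control a single lattice vector whose angle with the K\"ahler class is at most $\pi/6$.

We do not prove the cone conjecture or Yau's conjecture that there are finitely many deformation types in all. We show in \ref{appSec} that Yau's conjecture, and the finiteness of birational models up to isomorphism, are each equivalent to a bound for the covering radius.

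\tableofcontents

\section{Special real geometry of Calabi--Yau threefolds}

\subsection{The canonical metric of the extended K\"ahler cone}

By a {\bf Calabi--Yau threefold} we mean a smooth, simply connected, complex projective threefold $X$ with trivial canonical bundle. Put $\Lambda=H^2(X,\Z)=\operatorname{Pic}X$ and $V=\Lambda\otimes\R$. The K\"ahler classes are the ample classes in $V$. We write $\Mov(X)$ for the closed movable cone and $\vol$ for the volume function. The latter is continuous on $V$, is positive exactly on big classes, and equals the top self-intersection on nef classes \cite{La}.

A {\bf model} of $X$ is a Calabi--Yau threefold $Y$ together with a birational map $X\dashrightarrow Y$. Such a map is a composition of flops. It identifies the lattices, the movable cones and the volume functions, and it preserves the Hodge numbers \cite{Ko}. We denote corresponding classes by the same letter. We use the following result of Kawamata \cite{Ka}.

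\begin{itemize}
\item[(K)] Every big class in $\Mov(X)$ is nef on some model. Inside the big cone, the nef cones of the models are locally rational polyhedral and form a locally finite collection.
\end{itemize}

We shall also need singular varieties. A normal, projective, $\Q$-factorial threefold with canonical singularities and trivial canonical class will be called a {\bf weak Calabi--Yau threefold}. On any projective threefold, a nef and big class $A$ and an arbitrary class $D$ satisfy the Hodge index inequality
\begin{equation}\label{hodge} A^3\,(A\cdot D^2)\le (A^2\cdot D)^2. \end{equation}
By continuity it holds for all nef $A$.

\begin{lemma}\label{smallL}
Let $Y\dashrightarrow Y'$ be an isomorphism in codimension one between weak Calabi--Yau threefolds, and let $p:W\to Y$, $q:W\to Y'$ be a common resolution. If $p^*x=q^*x$, then $x\cdot y\cdot z$ has the same value on $Y$ and on $Y'$ for all $y,z$. The hypothesis holds if $x$ is nef on both threefolds.
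\end{lemma}

\pf For every class $y$ the difference $p^*y-q^*y$ is a divisor which is exceptional for both $p$ and $q$. Hence
\[ p^*x\cdot p^*y\cdot p^*z=p^*x\cdot p^*y\cdot q^*z=q^*x\cdot p^*y\cdot q^*z=q^*x\cdot q^*y\cdot q^*z. \]
The last statement follows by applying the negativity lemma \cite[3.39]{KM} to $p$ and to $q$. $\Box$

\begin{dof}
The {\bf special real hypersurface} of a Calabi--Yau threefold is
\[ \cH(X)=\{P\in\Mov(X)\mid \vol(P)=1\}. \]
Its {\bf canonical metric} at $P$ is the quadratic form on $V$ given by
\[ |x|_P^2=3\,(P^2\cdot x)^2-2\,P\cdot x^2, \]
where the products are taken on a model on which $P$ is nef.
\end{dof}

This is the form $-\frac13\partial^2\log h$ of \cite{C}, with $h$ the cubic form of the model. It does not depend on the model, by Lemma \ref{smallL}. Therefore it is invariant under $\Bir(X)$, and by (K) it is continuous in $P$. If we write $x=\lambda P+\xi$ with $P^2\cdot\xi=0$, then
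\begin{equation}\label{split}
P^2\cdot x=\lambda,\qquad |x|_P^2=\lambda^2+|\xi|_P^2,\qquad P\cdot x^2=\lambda^2-\tfrac12|\xi|_P^2 .
\end{equation}
By (\ref{hodge}) the form is positive semidefinite. It is definite if $P$ is ample on some model.

For an ample class $A$ on a model and a number $v$ we put
\[ K(A,v)=\{P\in\cH(X)\mid A^2\cdot P\le v\}. \]
This set is compact, because $A^2$ is positive on the nonzero pseudo-effective classes.

\begin{dof}
The {\bf covering radius} at $P\in\cH(X)$ is
\[ R(P)=\sup_{x\in V}\ \inf_{D\in\Lambda}|x-D|_P. \]
The {\bf height} $\mu(P)$ is the infimum of the numbers $\lambda>0$ for which there is a lattice vector $\lambda P+\xi\in\Lambda$ with $P^2\cdot\xi=0$ and $3|\xi|_P^2\le\lambda^2$.
\end{dof}

Thus the height measures the shortest lattice vector whose angle with $P$ is at most $\pi/6$. Nothing is assumed about the positivity of this vector.

\begin{lemma}\label{muL}
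We have $\mu(P)\le 3R(P)$. The function $R$ is bounded on compact subsets of $\cH(X)$.
\end{lemma}

\pf Let $r>R(P)$ and choose $\lambda P+\xi\in\Lambda$ at distance at most $r$ from $2rP$. Then $r\le\lambda\le3r$ and
\[ |\xi|_P^2\le r^2-(\lambda-2r)^2=\tfrac13\lambda^2-\tfrac13(2\lambda-3r)^2. \]
This gives the first statement. The second follows from $R(P)\le\sum|e_i|_P$, where $(e_i)$ is a basis of $\Lambda$. $\Box$

\subsection{Intersection numbers under flops and contractions}

We need two standard facts from the minimal model program for threefolds \cite{KM,Sh}. They are obtained by writing a big class as ample plus effective and taking a small multiple of the effective part as a boundary. Let $Y$ be a weak Calabi--Yau threefold.

\begin{itemize}
\item[(M1)] Suppose that $A$ is nef and big and that $A+\epsilon B$ is not nef for any $\epsilon>0$. Then there is an extremal ray, spanned by a curve $C$, with $A\cdot C=0$ and $B\cdot C<0$. The ray has a birational contraction, which is either divisorial, or small and admits a flop. In both cases the result is a weak Calabi--Yau threefold on which $A$ is nef.
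\item[(M2)] There is no infinite sequence of flops of rays which are all negative on one fixed big class.
\end{itemize}

We call the flops and divisorial contractions in (M1) {\bf elementary steps}.

\begin{lemma}\label{flopL}
Let $Y\dashrightarrow Y^+$ be the flop of the ray spanned by $C$. There is a number $k\ge0$ such that
\[ (x^3)_{Y^+}=(x^3)_Y-k\,(x\cdot C)^3\qquad\mbox{for all classes }x. \]
\end{lemma}

\pf A class with $x\cdot C=0$ is pulled back from the small contraction, so Lemma \ref{smallL} applies to it. The difference of the two trilinear forms therefore vanishes as soon as one argument is orthogonal to $C$. This gives the formula for some real number $k$.

To find the sign, let $x$ be ample on $Y^+$, so that $x\cdot C<0$. On a common resolution write $L=q^*x$ and $p^*x=L+G$. Since $G$ is exceptional for $p$ and $q$, we have $(L+G)^2\cdot G=0=L^2\cdot G$. Hence
\[ (x^3)_Y=(L+G)^2\cdot L=L^3+L\cdot G^2\le L^3=(x^3)_{Y^+} \]
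by (\ref{hodge}). So $k\ge0$. $\Box$

\begin{lemma}\label{divL}
Let $\pi:Y\to Z$ be an extremal divisorial contraction, and let $A$ be a nef and big class which vanishes on its ray. For any class $D$, the numbers $A^3$ and $A^2\cdot D$ are the same on $Y$ and on $Z$, and
\[ (A\cdot D^2)_Z\ge(A\cdot D^2)_Y. \]
\end{lemma}

\pf Let $E$ be the exceptional divisor. We have $A=\pi^*\pi_*A$ and $D=\pi^*\pi_*D+eE$ for some number $e$. The product of $E$ with two pulled back classes is zero. This gives the first assertion and the equation $(A\cdot D^2)_Y=(A\cdot D^2)_Z+e^2A\cdot E^2$. Finally $A\cdot E^2\le0$ by (\ref{hodge}), since $A^2\cdot E=0$. $\Box$

\subsection{A numerical criterion for bigness after contraction}

The following elementary lemma contains all the estimates that we need.

\begin{lemma}\label{pathL}
Consider a continuous, piecewise smooth path $(s,a,b,c)$ in $\R^4$ along which
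\begin{equation}\label{rules}
da=3b\,ds,\qquad db=2c\,ds,\qquad dc\ge0,\qquad a\ge0,\qquad ac\le b^2 .
\end{equation}
Put $\Delta=4ac-3b^2$. Assume that the path starts at $(0,a_0,b_0,c_0)$ with $b_0>0$ and $\Delta_0>0$, and put
\[ \delta=\frac{c_0^2}{\sqrt{\Delta_0}},\qquad T=2s+\frac{b_0}{c_0}. \]
Then $b$, $c$ and $T$ are positive along the whole path, and
\[ c^4\le\delta^2\Delta,\qquad \frac{c_0^3}{\delta^2}\le a\le T^2\,(c_0+\delta T). \]
\end{lemma}

Note that $s$ is not assumed to be monotone.

\medskip
\pf By (\ref{rules}) we have $d\Delta=4a\,dc\ge0$. So $\Delta$ stays positive, which forces $a>0$ and $c\ge c_0>0$. The last inequality of (\ref{rules}) gives
\[ \Delta\le ac\le b^2. \]
In particular $b$ never vanishes, and so it stays positive. Next,
\[ d\Bigl(\frac{\Delta}{c^4}\Bigr)=\frac{4(ac-\Delta)}{c^5}\,dc\ge0. \]
Hence $c^4\le\delta^2\Delta$. It follows that $a\ge\Delta/c\ge c_0^3/\delta^2$ and that $b\ge c^2/\delta$. Finally,
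\[ d\Bigl(2s-\frac bc\Bigr)=\frac{b}{c^2}\,dc\ge\frac{dc}{\delta}. \]
Integration gives $T-b/c\ge(c-c_0)/\delta\ge0$. Therefore $0<b/c\le T$ and $c\le c_0+\delta T$. We conclude that $a\le c\,(b/c)^2\le T^2(c_0+\delta T)$. $\Box$

\begin{dof}
A pair $(H,D)$ of real divisor classes on a weak Calabi--Yau threefold is called {\bf admissible} if $H$ is nef and the numbers
\[ a_0=H^3,\qquad b_0=H^2\cdot D,\qquad c_0=H\cdot D^2 \]
satisfy $b_0>0$ and $\Delta_0=4a_0c_0-3b_0^2>0$.
\end{dof}

For $P\in\cH(X)$ and $D=\lambda P+\xi$, formula (\ref{split}) gives
\begin{equation}\label{angle}
b_0=\lambda,\qquad c_0=\lambda^2-\tfrac12|\xi|_P^2,\qquad \Delta_0=\lambda^2-2|\xi|_P^2 .
\end{equation}
So $(P,D)$ is admissible if and only if the angle between $P$ and $D$ is less than $\arctan(1/\sqrt2)$.

\begin{thm}\label{critThm}
Let $(H,D)$ be an admissible pair on a weak Calabi--Yau threefold $X$, and put $\delta=c_0^2/\sqrt{\Delta_0}$.
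\begin{itemize}
\item[(i)] There is a finite sequence of elementary steps $X\dashrightarrow Z$ such that $D$ is nef on $Z$ and
\[ 0<(D^3)_Z\le\frac{(H\cdot D^2)^2}{\sqrt{4\,H^3\,(H\cdot D^2)-3\,(H^2\cdot D)^2}} . \]
The right hand side is computed on $X$ and equals $\delta$.
\item[(ii)] Let $t\ge0$ and $T=2t+b_0/c_0$. There is a finite sequence of elementary steps $X\dashrightarrow Z_t$ such that $A=H+tD$ is nef and big on $Z_t$ and satisfies there
\[ A^2\cdot H\le A^3\le T^2(c_0+\delta T). \]
\end{itemize}
\end{thm}

\pf Put $A_s=H+sD$. A {\em position} is a pair $(Y,s)$, where $Y$ is obtained from $X$ by elementary steps and $A_s$ is nef on $Y$. To a position we attach the numbers
\[ a=A_s^3,\qquad b=A_s^2\cdot D,\qquad c=A_s\cdot D^2, \]
computed on $Y$.

We start at $(X,0)$ and proceed as follows. At a position $(Y,s)$ let $\epsilon=1$ if $D^3>0$ on $Y$, and let $\epsilon=-1$ otherwise. We move $s$ in the direction $\epsilon$ for as long as $A_s$ is nef. If we reach an endpoint, we choose a ray with $A_s\cdot C=0$ and $\epsilon D\cdot C<0$, perform the elementary step and repeat. To apply (M1) we need $A_s$ to be big at the endpoint. This is checked next, by induction on the number of steps.

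\smallskip
{\em The numbers $(s,a,b,c)$ follow a path as in Lemma \ref{pathL}.} While $Y$ is fixed we have $da=3b\,ds$, $db=2c\,ds$ and $dc=D^3\,ds$. The choice of $\epsilon$ makes $dc\ge0$. The two remaining inequalities of (\ref{rules}) hold because $A_s$ is nef. A flop does not change $a$, $b$ or $c$, by Lemma \ref{flopL} and $A_s\cdot C=0$. A divisorial contraction preserves $s$, $a$ and $b$ and does not decrease $c$, by Lemma \ref{divL}. In this case we join the two points by a segment. It satisfies (\ref{rules}), because $ac\le b^2$ holds at both ends.

Lemma \ref{pathL} now gives, at every position,
\begin{equation}\label{lower}
\vol(A_s)=a\ge c_0^3/\delta^2>0,\qquad s>-b_0/(2c_0).
\end{equation}
So $A_s$ is always big, and a move with $\epsilon=-1$ always reaches an endpoint.

\smallskip
{\em The process takes finitely many steps.} Each divisorial contraction lowers the Picard number. If the process were infinite, it would therefore end with an infinite sequence of flops, at parameters $s_1,s_2,\dots$ All threefolds in this sequence have the same volume function.

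By Lemma \ref{flopL}, a flop with $\epsilon D\cdot C<0$ does not decrease $\epsilon D^3$. Hence $\epsilon$ is constant along the sequence, and $(s_i)$ is monotone.

Suppose that $s_i$ converges to a finite limit $s_\infty$. Then $A_{s_\infty}$ is big by (\ref{lower}). So $A_{s'}$ is big for $s'=s_\infty+\epsilon\eta$ with $\eta>0$ small. The $i$-th flopped curve satisfies $A_{s'}\cdot C=(s'-s_i)\,D\cdot C<0$. This contradicts (M2).

Otherwise $\epsilon=1$ and $s_i\to\infty$. Let $d_1>0$ be the value of $D^3$ at the beginning of the sequence. Along the sequence $a$ is a piecewise cubic $C^2$ function of $s$ with $a'''\ge6d_1$, and $a$, $a'$, $a''$ are positive. Thus $\vol(A_{s_i})\ge d_1(s_i-s_1)^3$. Dividing by $s_i^3$ we obtain $\vol(D)\ge d_1$. So $D$ is big, and all the flopped rays are negative on it. This again contradicts (M2).

\smallskip
{\em Conclusion.} The process ends on a threefold $Z$ on which $d=D^3>0$ and $A_s$ is nef for all large $s$. Hence $D$ is nef on $Z$. As $s\to\infty$ we have $a\sim ds^3$, $b\sim ds^2$ and $c\sim ds$, so that $c^4/\Delta\to d^2$. Lemma \ref{pathL} gives $d\le\delta$, which proves (i).

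The parameter runs continuously from $0$ to $\infty$, so there is a position $(Z_t,t)$. At this position $A^2\cdot H=a-tb\le a$, and the bound for $a$ is that of Lemma \ref{pathL}. This proves (ii). $\Box$

\medskip\noindent
{\bf Example 1:} The constant $3/4$ in the condition $a_0c_0>\frac34b_0^2$ cannot be lowered. Let $X\subset\mathbb P^2\times\mathbb P^2$ be a general hypersurface of bidegree $(3,3)$, with hyperplane classes $D_1$ and $D_2$. They span both the nef cone and the pseudo-effective cone, and $X$ admits no elementary step. For $H=D_1+\eta D_2$ and $D=D_1$ we find
\[ \frac{a_0c_0}{b_0^2}=\frac{3(1+\eta)}{(2+\eta)^2}. \]
This tends to $3/4$ as $\eta\to0$, but $D$ is not big. The bound in (i) is sharp as well, since it is attained for $D=H$.

\medskip\noindent
{\bf Example 2:} The contractions cannot be avoided. Suppose that an extremal contraction of $X$ maps a divisor $E$ to a point, and let $L$ be the pull back of an ample class. For every $k$ the pair $(L-\eta E,\,L-kE)$ is admissible when $\eta>0$ is small enough. But $L-kE$ is not pseudo-effective on $X$ for large $k$.

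\medskip
If there are no divisorial contractions, we obtain a version of the completeness theorem of \cite{CNS} which allows infinitely many flops.

\begin{cor}\label{completeCor}
If no model of the Calabi--Yau threefold $X$ has a divisorial contraction, then the canonical metric on $\cH(X)$ is definite and complete.
\end{cor}

\pf Let $P\in\cH(X)$, $P^2\cdot\xi=0$ and $2|\xi|_P^2<1$. By (\ref{angle}) and Theorem \ref{critThm}, the classes $P\pm\xi$ are nef and big on suitable models. Since the big cone contains no line, the metric is definite. Moreover $\cH(X)$ has no boundary. For a fixed ample class $A$ we obtain $|A^2\cdot\xi|\le\sqrt2\,|\xi|_P\,A^2\cdot P$ for all tangent vectors $\xi$. So the proper function $P\mapsto\log(A^2\cdot P)$ is Lipschitz, and the metric is complete. $\Box$

\section{Compactness and finiteness}

\subsection{The polarization associated to a class of bounded height}

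We use the following three results. The first two are special cases of Birkar's \cite[Corollaries 1.4 and 1.6]{Bi}, and the third is Siu's inequality \cite[Theorem 2.2.15]{La}.

\begin{itemize}
\item[(B1)] There is an integer $m$ such that $|mN|$ defines a birational map for every big Weil divisor $N$ on a weak Calabi--Yau threefold.
\item[(B2)] For every $w$ there is a $w'$ with the following property. If $L$ is a nef and big prime divisor with $L^3\le w$ on a Calabi--Yau threefold $Y$, then $Y$ carries a very ample divisor $A$ with $A^3\le w'$ and $A^2\cdot L\le w'$.
\item[(S)] If $\alpha$ and $\beta$ are nef real classes on a projective threefold and $\alpha^3>3\,\alpha^2\cdot\beta$, then $\alpha-\beta$ is big.
\end{itemize}

\begin{prop}\label{polProp}
For every $r>0$ there is a number $v$ with the following property. Let $X$ be any Calabi--Yau threefold and let $P\in\cH(X)$ satisfy $\mu(P)<r$. Then there is a very ample divisor $A$ on some model of $X$ such that $A^3\le v$ and $P\in K(A,v)$.
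\end{prop}

\pf By (K) we may assume that $P$ is nef on $X$. Taking a multiple of a lattice vector as in the definition of $\mu$, we find
\[ N=\lambda P+\xi\in\Lambda,\qquad 10\le\lambda\le r+10,\qquad 3|\xi|_P^2\le\lambda^2 . \]
Put $D=N-P$. For the pair $(P,D)$, formula (\ref{angle}) gives $b_0=\lambda-1$ and
\[ (r+10)^2\ge c_0\ge\Delta_0=(\lambda-1)^2-2|\xi|_P^2\ge\Bigl(\frac{81}{100}-\frac23\Bigr)\lambda^2>1. \]
So the pair is admissible, and $c_0$, $\delta$ and $b_0/c_0$ are bounded in terms of $r$. We apply Theorem \ref{critThm}(ii) with $t=1$. It gives $f:X\dashrightarrow Z$ such that the Weil divisor $N_Z=f_*N$ is nef and big and
\[ N_Z^2\cdot f_*P\le N_Z^3\le u, \]
where $u$ depends only on $r$.

Let $p:W\to X$ and $q:W\to Z$ be a common resolution which also resolves the linear system $|mN_Z|$ of (B1). Write $q^*(mN_Z)\sim_\Q M+F$, where $|M|$ is base point free and defines a birational morphism, and $F$ is effective. The classes $M$, $q^*N_Z$ and $p^*P$ are nef. Hence
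\[ M^2\cdot p^*P\le m^2\,(q^*N_Z)^2\cdot p^*P=m^2\,N_Z^2\cdot f_*P\le m^2u . \]
Since $M^3\ge1$, it follows from (S) that $kM-p^*P$ is big for $k=3m^2u+1$.

Choose $M$ general in its linear system and put $L=p_*M$. This is a prime divisor on $X$ which is movable and big, and $kL-P$ is big. Push forward under $f$ does not decrease the volume, and $mN_Z-f_*L$ is linearly equivalent to an effective divisor. Therefore $\vol(L)\le m^3u$.

By (K) there is a model $Y$ on which $L$ is nef. By (B2) with $w=m^3u$, it carries a very ample divisor $A$ with $A^3\le w'$ and $A^2\cdot L\le w'$. Since $kL-P$ is big on $Y$, we have $A^2\cdot P\le kw'$. Thus $v=kw'$ has the required property. $\Box$

\subsection{Compactness modulo birational automorphisms}

The period map of a moduli space of polarized Calabi--Yau threefolds has finite fibres, and flops preserve the polarized Hodge structure on $H^3$. This is the source of the following theorem of Szendr\H{o}i \cite{Sz}.

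\begin{itemize}
\item[(Sz)] Let $X$ be a Calabi--Yau threefold and $v>0$. Up to isomorphism there are only finitely many pairs $(Y,A)$, where $Y$ is a Calabi--Yau threefold birational to $X$ and $A$ is an ample divisor class on $Y$ with $A^3\le v$.
\end{itemize}

\begin{thm}\label{mahlerThm}
Let $X$ be a Calabi--Yau threefold. For a subset $S\subset\cH(X)$ the following conditions are equivalent.
\begin{itemize}
\item[(i)] There is a compact set $K\subset\cH(X)$ with $S\subset\Bir(X)\cdot K$.
\item[(ii)] The covering radius $R$ is bounded on $S$.
\item[(iii)] The height $\mu$ is bounded on $S$.
\end{itemize}
\end{thm}

\pf The function $R$ is invariant under $\Bir(X)$. So Lemma \ref{muL} shows that (i) implies (ii) and that (ii) implies (iii).

Assume that $\mu<r$ on $S$, and let $v$ be as in Proposition \ref{polProp}. Choose representatives $(Y_j,A_j)$ for the finitely many isomorphism classes in (Sz), together with birational maps $\phi_j:X\dashrightarrow Y_j$. Let $K$ be the union of the compact sets $K(A_j,v)$.

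For $P\in S$, the proposition gives a model $\phi:X\dashrightarrow Y$ and an ample class $A$ on $Y$ with $A^3\le v$ and $A^2\cdot\phi_*P\le v$. There is an isomorphism $\iota:(Y,A)\to(Y_j,A_j)$ for some $j$. The element $\phi_j^{-1}\circ\iota\circ\phi$ of $\Bir(X)$ maps $P$ into $K(A_j,v)$. This proves (i). $\Box$

\subsection{Finiteness of deformation types}

\begin{thm}\label{finThm}
For every $r>0$, the Calabi--Yau threefolds which have a K\"ahler class $P$ with $P^3=1$ and $\mu(P)<r$ form finitely many deformation types. The covering radius at all such classes is bounded by a number depending only on $r$.
\end{thm}

By Lemma \ref{muL}, the hypothesis holds whenever $R(P)<r/3$.

\medskip
\pf We reduce to finitely many birational classes by passing to generic members of the moduli spaces.

Polarized Calabi--Yau threefolds with a given Hilbert polynomial have a coarse moduli space of finite type over $\overline\Q$, see \cite{V}. It has pure dimension $h^{2,1}(Y)$ near a point $(Y,A)$, because deformations are unobstructed and $H^2(Y,\mathcal O_Y)=0$. Call $Y$ {\em generic} if it cannot be defined over an algebraically closed field of transcendence degree less than $h^{2,1}(Y)$ over $\Q$.

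If $Y$ is defined over an algebraically closed subfield of $\C$, then so are all its line bundles, since its Picard scheme is discrete. The same then holds for all its models, since each is the Proj of the section ring of a line bundle. This has two consequences.
\begin{itemize}
\item[(a)] For any polarization $A$, the threefold $Y$ is generic if and only if $(Y,A)$ is a generic point, over $\overline\Q$, of a component of its moduli space. In particular every Calabi--Yau threefold has arbitrarily small generic deformations.
\item[(b)] Every model of a generic threefold is generic.
\end{itemize}

The group $G=\operatorname{Aut}(\C/\overline\Q)$ is transitive on the generic complex points of an irreducible variety over $\overline\Q$. For $\sigma\in G$ the conjugate $Y^\sigma$ is isomorphic to $Y$ as an abstract scheme. So conjugation preserves the Picard lattice, intersection numbers, cones, volumes and models. Moreover $Y^\sigma$ is deformation equivalent to $Y$, because the two Hilbert points lie on the same irreducible component of a Hilbert scheme.

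Let $v$ be as in Proposition \ref{polProp}. Very ample divisors with $A^3\le v$ on smooth threefolds have finitely many Hilbert polynomials. By (a) there are thus finitely many pairs $(Y_j,A_j)$ such that every pair $(Y,A)$, with $Y$ generic and $A$ very ample of degree at most $v$, is conjugate to one of them.

Now let $(X,P)$ be as in the theorem. Under a small deformation the class $P$ stays K\"ahler, and the lattice and the cubic form do not change. So we may assume that $X$ is generic. By Proposition \ref{polProp} and (b), after a conjugation $X$ is a model of some $Y_j$ and $P$ lies in the compact set $K(A_j,v)\subset\cH(Y_j)$. By (K), only finitely many models of $Y_j$ have a nef cone which meets this set. This proves the first statement. The second follows because $R$ is bounded on each of the sets $K(A_j,v)$, by Lemma \ref{muL}. $\Box$

\medskip\noindent
{\bf Remark 1:} Thus one lattice vector near the direction of $P$ controls the entire lattice, including its rank, as well as the second Chern class and the third Betti number. The bounds are not effective.

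\medskip\noindent
{\bf Remark 2:} The height also has a universal lower bound. For a lattice vector as in the definition of $\mu$, formula (\ref{angle}) gives $\delta\le\sqrt3\,\lambda^3$. By (B1), big Weil divisors have volume at least $m^{-3}$. Hence Theorem \ref{critThm}(i) gives $\mu(P)\ge 3^{-1/6}/m$ for all $X$ and all $P$.

\subsection{Appendix: Gauge couplings and the finiteness conjectures}\label{appSec}

Let $P\in\cH(X)$ be a K\"ahler class on some model, and let $\rho$ be the rank of $\Lambda$. The electric charges form the dual lattice $\Lambda^*$. Up to a fixed normalization, the gauge coupling of a charge is its length in the metric dual to $|\cdot|_P$. Let $e(P)$ be the smallest length of a nonzero element of $\Lambda^*$. The transference theorem \cite{Ba} states that
\[ \tfrac12\le R(P)\,e(P)\le\tfrac{\rho}{2}. \]

\begin{cor}\label{weakCor}
Let $P_i\in\cH(X)$ be K\"ahler classes on models of $X$. Then $e(P_i)\to0$ if and only if the sequence eventually leaves $\Bir(X)\cdot K$ for every compact set $K\subset\cH(X)$. In particular, $e(P_i)\to0$ if the distance from $P_i$ to a fixed orbit of $\Bir(X)$, in the canonical metric, tends to infinity.
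\end{cor}

\pf For the equivalence, apply Theorem \ref{mahlerThm} to the subsequences of $(P_i)$. For the last statement, note that the convex hull of a compact set $K\subset\cH(X)$ consists of big movable classes. It projects radially to a compact subset of $\cH(X)$, on which the metric is bounded. So $K$ has finite diameter. $\Box$

\medskip
Finally we state what the theorems give for the open conjectures. Denote by $r(Y)$ the infimum of $R$ over the K\"ahler classes of unit volume on $Y$.

\begin{cor}\label{conjCor}
\begin{itemize}
\item[(i)] There are finitely many deformation types of Calabi--Yau threefolds if and only if there is a number $r_0$ such that each of them has a member $Y$ with $r(Y)<r_0$.
\item[(ii)] A Calabi--Yau threefold $X$ has finitely many models up to isomorphism if and only if $r(Y)$ is bounded as $Y$ ranges over the models.
\item[(iii)] If $R$ is bounded on $\cH(X)$, then Morrison's cone conjecture holds for the movable cone of $X$: the action of $\Bir(X)$ on the convex hull of the rational points of $\Mov(X)$ has a rational polyhedral fundamental domain.
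\end{itemize}
\end{cor}

\pf In (i) and (ii) the necessity of the bound is clear. Its sufficiency in (i) is Theorem \ref{finThm}. In (ii), Theorem \ref{mahlerThm} shows that every model is isomorphic to one whose nef cone meets a fixed compact subset of $\cH(X)$. There are finitely many of these, by (K).

In (iii), Theorem \ref{mahlerThm} gives $\cH(X)=\Bir(X)\cdot K$ with $K$ compact. By (K), the set $K$ lies in a rational polyhedral cone $\Pi\subset\Mov(X)$. So the translates of $\Pi$ cover the interior of $\Mov(X)$. By Looijenga's theorem \cite[Proposition 4.1 and Application 4.14]{Lo}, this implies the existence of a rational polyhedral fundamental domain. $\Box$

\end{document}
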